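# Exact C\*-algebras with the local lifting property are nuclear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every locally reflexive C\*-algebra with Kirchberg's local lifting property (LLP) is nuclear, and that a C\*-algebra is nuclear as soon as its tensor product with $C_r^*(\mathbb F_2)$ has a unique C\*-norm. We also prove that $C_r^*(G)$ has the LLP only if $G$ is amenable. The method transplants the $\ell^p$-representations of free groups into an arbitrary non-injective von Neumann algebra. It also shows that every non-amenable action of a discrete group has exotic $\ell^p$-pseudofunction crossed products after tensoring with $C_r^*(\mathbb F_2)$. Finally, we answer a question of Samei and Wiersma by showing that $C^*(\mathrm{PF}_p^*(G))\ne C^*_{\ell^p}(G)$ for $G=\mathrm{SL}_3(\mathbb Z)$.

## 1. Introduction

Throughout, $\otimes$ is the minimal and $\odot$ the algebraic tensor product, and $G$ is a discrete group.

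The exotic completions of Brown–Guentner [BG], Samei–Wiersma [SW] and Krajczok–Samei–Siebenand–Skalski [KSSS] are detected by positive definite functions that are $p$-summable for some $p>2$ but not tempered. The model is Haagerup's function $w\mapsto c^{|w|}$ on a free group. Using such functions has typically required a free subgroup or a strong form of the Haagerup property. We show how to use them in any non-injective von Neumann algebra. The main consequences concern nuclearity itself.

### Nuclearity and the LLP

Nuclearity has three classical weakenings: exactness (or the still weaker local reflexivity), the weak expectation property (WEP), and the LLP. See [BO, O, P2] for background. The following was known about their combinations.

- Local reflexivity and the WEP imply nuclearity (Effros–Haagerup [EH]).
- The WEP and the LLP do not imply nuclearity (Pisier [P1]).
- Local reflexivity and the LLP imply nuclearity for QWEP algebras, that is, for quotients of algebras with the WEP. Indeed, for these the LLP implies the WEP (Kirchberg [K]).

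Kirchberg's conjecture that every C\*-algebra is QWEP would have settled the third case, but the conjecture is false [JNVWY]. To my knowledge the third case has remained open, even for exact algebras.

**Theorem A.** *For a C\*-algebra $A$ the following are equivalent.*

1. *$A$ is nuclear.*
2. *$A$ is locally reflexive and has the LLP.*
3. *$A\otimes_{\max}C_r^*(\mathbb F_2)=A\otimes C_r^*(\mathbb F_2)$.*

*In particular, every exact C\*-algebra with the LLP is nuclear.*

According to the recent preprint [ZD], local reflexivity is strictly weaker than exactness.

Theorem A follows from a statement about von Neumann algebras. For a von Neumann algebra $M$ and a C\*-algebra $B$, the *normal* norm on $M\odot B$ is the supremum over commuting pairs of representations whose $M$-part is normal [EL].

**Theorem B.** *Let $B$ be either $\mathcal B(\ell^2)$ or $C_r^*(\mathbb F_2)$. A von Neumann algebra $M$ is injective if and only if the normal and minimal norms on $M\odot B$ coincide.*

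It follows from [K] that $C_r^*(G)$ fails the LLP when $G$ is non-amenable and hyperlinear. See [PRS] for related obstructions, and [R, I] for the recent failure of the LLP for the full algebra $C^*(\mathbb F_2\times\mathbb F_2)$. Our result needs neither hyperlinearity nor exactness.

**Theorem C.** *The algebra $C_r^*(G)$ has the LLP if and only if $G$ is amenable.*

### Exotic completions

Let $\rtimes_{\mathrm{PF}_p}$ be the crossed product functor of [KSSS]. Inequality of two completions means that the canonical surjection is not injective.

The best general result on these functors is [KSSS, Theorem 5.3]. It says that if $G$ has the integrable Haagerup property and $A\rtimes_{\max}G\neq A\rtimes_rG$, then $A\rtimes_{\mathrm{PF}_p}G\ne A\rtimes_rG$ for *some* $p$. We treat all groups, all non-amenable actions and all $p$, at the cost of one fixed tensor factor.

**Theorem D.** *Let $G$ act non-amenably on a C\*-algebra $A$, and let $D=A\otimes C_r^*(\mathbb F_2)$, with the trivial action on the second factor. Then $D\rtimes_{\mathrm{PF}_p}G\neq D\rtimes_rG$ for every $2<p<\infty$. Infinitely many of these completions are distinct, and for all $p>2$ close enough to $2$ they also differ from $D\rtimes_{\max}G$.*

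Whether $C^*(\mathrm{PF}_p^*(G))$ always equals the Brown–Guentner algebra $C^*_{\ell^p}(G)$ was asked in [SW], and is recorded as open in [KSSS].

**Theorem E.** *If $G$ contains $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$, for example if $G=\mathrm{SL}_3(\mathbb Z)$, then $C^*(\mathrm{PF}_p^*(G))\neq C^*_{\ell^p}(G)$ for every $2<p<\infty$.*

I do not know whether the factor $C_r^*(\mathbb F_2)$ can be removed from Theorem D. In particular, this paper does not decide whether every non-amenable group has an exotic group C\*-algebra.

### The idea

A finite non-injective von Neumann algebra $N$ contains, after cutting by a projection, unitaries $u_1,\dots,u_n$ with a large spectral gap. They need not be free. Nevertheless, the gap forces the map $\lambda(w)\mapsto c^{|w|}u(w)$ to be completely positive on the free group factor for some $c$ much larger than $n^{-1/2}$. This map is too strongly correlated with the $u_i$ to be weakly nuclear.

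## 2. Standard facts

We write $x_1,\dots,x_n$ for the generators of $\mathbb F_n$, $|w|$ for word length, and $L(\mathbb F_n)$ for the group von Neumann algebra. The abbreviation ucp means unital completely positive. Conditional expectations need not be normal. Inner products are linear in the first variable.

A ucp map into a von Neumann algebra is *weakly nuclear* if it is a point-ultraweak limit of maps that factor through matrix algebras by completely positive contractions.

**(F1)** $A$ has the LLP if and only if $A\otimes_{\max}\mathcal B(\ell^2)=A\otimes\mathcal B(\ell^2)$ [K].

**(F2)** The canonical map $A^{**}\odot B\to(A\otimes B)^{**}$ is min-continuous if $A$ is locally reflexive or if $B$ is exact. Exact algebras are locally reflexive [BO, Chapter 9]. The algebra $C_r^*(\mathbb F_2)$ is exact.

**(F3)** Let $\Theta:B\to N\subset\mathcal B(H)$ be ucp. The product map $N'\odot B\to\mathcal B(H)$, $a\otimes b\mapsto a\Theta(b)$, is contractive for the normal norm, by Stinespring's theorem and commutant lifting. It is contractive for the minimal norm if and only if $\Theta$ is weakly nuclear [BO, Theorem 3.8.5].

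**(F4)** $A$ is nuclear if and only if $A^{**}$ is injective. If $M$ is injective, the normal and minimal norms on $M\odot B$ agree for all $B$. Injectivity passes to commutants, corners and crossed products by $\mathbb R$ [C, EL, BO].

**(F5)** Given contractions $a_1,\dots,a_n$, let $T(w)$ be obtained from the reduced word $w$ by substituting $a_i$ for $x_i$ and $a_i^*$ for $x_i^{-1}$. Then $T$ is an operator-valued positive definite function on $\mathbb F_n$ [Bz, Bc]. In particular, $c^{|w|}$ is positive definite for $0<c\le1$ [H1]. We denote its GNS triple by $(\pi_c,H_c,\Omega)$.

**(F6)** A square-summable positive definite function has the form $\langle\lambda(\cdot)\xi,\xi\rangle$ [D, 13.8.6].

We also use the inequality
$$\Big\|\sum b_ic_i\Big\|\le\Big\|\sum b_ib_i^*\Big\|^{1/2}\Big\|\sum c_i^*c_i\Big\|^{1/2}.\tag{1}$$

Let $P_i^\pm$ be the projection of $\ell^2(\mathbb F_n)$ onto the words beginning with $x_i^{\pm1}$. These projections are mutually orthogonal, and $\lambda(x_i)=P_i^+\lambda(x_i)+\lambda(x_i)P_i^-$. Hence (1) gives, for contractions $a_i$ in a unital C\*-algebra $D$,
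$$\Big\|\sum_{i=1}^n a_i\otimes\lambda(x_i)\Big\|_{D\otimes_{\max}\mathcal B(\ell^2(\mathbb F_n))}\le2\sqrt n.\tag{2}$$
The same bound therefore holds for the minimal norm.

## 3. Four lemmas

**Lemma 1.** *Let $\sigma$ be a nonzero unitary representation of a discrete group $\Gamma$ without almost invariant vectors. There are an integer $d\ge2$ and $\kappa\in[d^{-1/2},1)$ with the following property. For each $l\ge1$ and $n=d^l$, there is a homomorphism $u:\mathbb F_n\to\Gamma$ such that*
$$\Big\|\sum_{|w|=m}\sigma(u(w))\Big\|\le(4\kappa^ln)^m\qquad(m\ge0).$$

*Proof.* There is a finite symmetric set $S\ni1$ with $\rho:=\big\||S|^{-1}\sum_{s\in S}\sigma(s)\big\|<1$. Put $d=|S|$ and $\kappa=\max(\rho,d^{-1/2})$. Let $u(x_1),\dots,u(x_n)$ list all products of $l$ elements of $S$, with multiplicity.

Put $\chi_m=\sum_{|w|=m}\sigma(u(w))$. Then $\|\chi_1\|\le R:=2\rho^ln$, and
$$\chi_1^2=\chi_2+2n,\qquad \chi_1\chi_m=\chi_{m+1}+(2n-1)\chi_{m-1}\quad(m\ge2).$$
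Thus $\|\chi_{m+1}\|\le R\|\chi_m\|+2n\|\chi_{m-1}\|$. The number $\beta=R+\sqrt{2n}$ satisfies $\beta^2\ge R\beta+2n$, so $\|\chi_m\|\le\beta^m$ by induction. Finally, $\beta\le4\kappa^ln$. ∎

The next lemma combines this with the hypertrace argument of Connes and Haagerup [C, H2].

**Lemma 2.** *Let $N\subset\mathcal N$ be a unital inclusion of von Neumann algebras with faithful normal semifinite traces $\tau$ and $\mathrm{Tr}$, not assumed compatible. Suppose there is no conditional expectation of $\mathcal N$ onto $N$. Let $e_j\uparrow1$ be a net of $\tau$-finite projections in $N$.*

*Then there is a nonzero projection $e\in N$, dominated by some $e_j$, with the following property. For every $\varepsilon>0$ there are arbitrarily large $n$ and homomorphisms $u:\mathbb F_n\to\mathcal U(eNe)$ such that*
$$\Big\|\sum_{|w|=m}\operatorname{Ad}u(w)\Big\|_{\mathcal B(L^2(e\mathcal Ne,\mathrm{Tr}))}\le(\varepsilon n)^m\qquad(m\ge0).\tag{3}$$

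*Proof.* Suppose there were conditional expectations $E_j:e_j\mathcal Ne_j\to e_jNe_j$ for all $j$. Then a point-ultraweak cluster point of the maps $X\mapsto E_j(e_jXe_j)$ would be a conditional expectation onto $N$. So, after cutting by some $e_j$, we may assume that $\tau$ is a state.

Let $Z$ be the centre of $N$. By Lemma 1, it suffices to find a nonzero projection $e\in Z$ such that the representation $\operatorname{Ad}$ of $\mathcal U(Ne)$ on $L^2(e\mathcal Ne)$ has no almost invariant vectors. Suppose there is none.

For each nonzero projection $e\in Z$, take almost invariant unit vectors $\zeta\in L^2(e\mathcal Ne)$ and a cluster point of the states $X\mapsto\mathrm{Tr}(\zeta^*X\zeta)$. This is an $\operatorname{Ad}\mathcal U(N)$-invariant state on $\mathcal N$ with value $1$ at $e$. Applying this to spectral projections, we see that for each self-adjoint $h\in Z$ the supremum of $\varphi(h)$ over invariant states $\varphi$ equals $\max\operatorname{sp}(h)\ge\tau(h)$.

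By Hahn–Banach, some invariant state $\varphi$ agrees with $\tau$ on $Z$. By the Dixmier approximation theorem it agrees with $\tau$ on $N$. The formula $\tau(E(X)a)=\varphi(Xa)$, for $a\in N$, then defines a conditional expectation $E:\mathcal N\to N$. This is a contradiction. ∎

**Lemma 3.** *Let $N$ be a von Neumann algebra with a faithful normal state $\tau$. Let $T:\mathbb F_n\to N$ be positive definite, with $T(1)=1$ and $\tau\circ T\in\ell^2(\mathbb F_n)$. Then $\lambda(w)\mapsto T(w)$ extends to a ucp map $L(\mathbb F_n)\to N$.*

*Proof.* The function $T$ extends to a normal ucp map $\widetilde T:C^*(\mathbb F_n)^{**}\to N$. Let $z$ be the central projection for which $C^*(\mathbb F_n)^{**}z=L(\mathbb F_n)$. By (F6), $\tau\circ\widetilde T$ is a vector state of $\lambda$, so $\tau(\widetilde T(1-z))=0$. Since $\tau$ is faithful, $\widetilde T(1-z)=0$. Hence $\widetilde T$ factors through $L(\mathbb F_n)$. ∎

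The last lemma substitutes for exactness. Inequality (2) can fail when the $\lambda(x_i)$ are replaced by random matrix models. We show that it survives, up to a constant, after removing a projection of small trace. The moment comparison is of the kind used in [HT, P3].

**Lemma 4.** *There is an absolute constant $C$ with the following property. Let $N$ have a faithful normal tracial state $\tau$, and let $u_1,\dots,u_n\in\mathcal U(N)$. Then there are*

- *contractions $V_1,\dots,V_n\in\mathcal B(\ell^2)$,*
- *a ucp map $\Lambda:\mathcal B(\ell^2)\to L(\mathbb F_n)$ with $\Lambda(V_i)=\lambda(x_i)$, and*
- *a projection $q\in N$ with $\tau(q)\ge3/4$,*

*such that $\big\|\sum_i qu_iq\otimes V_i\big\|_{\min}\le C\sqrt n$.*

*Proof.* **Moments.** Let $Y_1,\dots,Y_n$ be independent $k\times k$ matrices with independent centred complex Gaussian entries of variance $1/k$. Let $\operatorname{tr}$ be the normalized trace.

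In the polar decomposition $Y_i=U_i^{(k)}|Y_i|$, the unitary $U_i^{(k)}$ is Haar distributed and independent of $|Y_i|$. Moreover, $\mathbf E|Y_i|=b_k1$ for a scalar $b_k$. Since $\mathbf E\operatorname{tr}|Y_i|^2=1$ and $\mathbf E\operatorname{tr}|Y_i|^4=2$, Hölder's inequality gives $b_k^2\ge1/2$.

Put $S_k=\sum_iu_i\otimes U_i^{(k)}$ and $\tau_k=\tau\otimes\operatorname{tr}$. Then
$$\mathbf E\,\tau_k(|S_k|^{2k})\le2^k\,\mathbf E\,\tau_k\Big(\Big|\sum u_i\otimes Y_i\Big|^{2k}\Big)\le2^k\,\mathbf E\operatorname{tr}\Big|\sum Y_i\Big|^{2k}\le(2C_0^2n)^k$$
for an absolute constant $C_0$. The three inequalities are justified as follows.

- The first is Jensen's inequality, conditionally on the $U_i^{(k)}$.
- For the second, expand the power. The expected trace of any word in the $Y_i,Y_i^*$ is nonnegative by Wick's formula. Its coefficient is the trace of a unitary, so has modulus at most $1$.
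- For the third, $\sum Y_i$ is distributed as $\sqrt n\,Y_1$. The standard tail bound $\mathbf P(\|Y_1\|>t)\le e^{-kt^2/C_1}$, valid for $t\ge C_1$ with $C_1$ absolute, gives $\mathbf E\|Y_1\|^{2k}\le C_0^{2k}$.

Put $C=\sqrt8\,C_0$, and let $P_k$ be the spectral projection of $|S_k|$ for $(C\sqrt n,\infty)$. Then $\mathbf E\,\tau_k(P_k)\le4^{-k}$. Almost surely, therefore, $\sum_kk^3\tau_k(P_k)<\infty$.

By Voiculescu's asymptotic freeness theorem [HP, Section 4.3], we also have $\operatorname{tr}w(U^{(k)})\to0$ almost surely for every $w\ne1$. Fix a realization with both properties.

**Removing the large singular values.** View $P_k$ as a $k\times k$ matrix over $N$. If $s$ is the right support of one of its entries, then $s\otimes e_{11}$ is subequivalent to $P_k$, so $\tau(s)\le k\,\tau_k(P_k)$. The join $p_k$ of these $k^2$ supports satisfies
$$\tau(p_k)\le k^3\tau_k(P_k),\qquad P_k\big((1-p_k)\otimes1\big)=0.$$
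Choose $k_0$ so that $q=1-\bigvee_{k\ge k_0}p_k$ has trace at least $3/4$. Then $\|S_k(q\otimes1)\|\le C\sqrt n$ for all $k\ge k_0$.

Identify $\ell^2$ with $\bigoplus_{k\ge k_0}\mathbb C^k$, and put $V_i=\bigoplus_{k\ge k_0}U_i^{(k)}$. The norm estimate follows.

The images of the $V_i$ in a tracial ultraproduct $\prod_\omega M_k$ generate a copy of $L(\mathbb F_n)$. Let $\Lambda$ be the composition
$$\mathcal B(\ell^2)\longrightarrow\prod_kM_k\longrightarrow\prod_\omega M_k\longrightarrow L(\mathbb F_n)$$
of the block-diagonal expectation, the quotient map and the trace-preserving expectation. ∎

## 4. Proofs of Theorems A and B

### Proof of Theorem B

One direction is (F4). For the other, suppose that the two norms on $M\odot B$ agree and that $M\subset\mathcal B(H)$ is not injective. Say that a von Neumann algebra has property (W) if every ucp map from $B$ into it is weakly nuclear.

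**Step 1: passing to a semifinite algebra.** By (F3), the commutant $M'\mathbin{\bar\otimes}\mathcal B(L^2(\mathbb R))$ of $M\otimes1$ has (W). Let $N$ be the continuous core of $M'$, with its trace $\tau$ and dual action $\theta$. Takesaki duality [T] gives
$$M'\mathbin{\bar\otimes}\mathcal B(L^2(\mathbb R))\cong N\rtimes_\theta\mathbb R\subset N\mathbin{\bar\otimes}\mathcal B(L^2(\mathbb R)).$$
By (F4), $N$ is not injective.

The embedding $\iota:N\to N\rtimes_\theta\mathbb R$ sends $a$ to the function $s\mapsto\theta_{-s}(a)$. Slicing by a unit vector of $L^2(\mathbb R)$ supported in $[-1/j,1/j]$ gives normal ucp maps $\Phi_j:N\rtimes_\theta\mathbb R\to N$ with $\Phi_j\iota\to\mathrm{id}_N$ point-ultraweakly.

If $\Theta:B\to N$ is ucp, then each $\Phi_j\iota\Theta$ is weakly nuclear, and hence so is $\Theta$. Thus $N$ has (W). So does every corner $eNe$: given a ucp map into $eNe$, add $\psi(\cdot)(1-e)$ for a state $\psi$, apply (W), and compress by $e$.

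**Step 2: a map from the free group factor.** Apply Lemma 2 to $N\subset\mathcal B(L^2(N,\tau))$. Put $N_0=eNe$ and normalize $\tau(e)=1$. Fix $\varepsilon>0$, and take $u:\mathbb F_n\to\mathcal U(N_0)$ satisfying (3), with $\varepsilon n\ge1$.

Let $Q$ be the rank-one projection onto the vector $e\in L^2(N,\tau)$. Then
$$\sum_{|w|=m}|\tau(u(w))|^2=\sum_{|w|=m}\mathrm{Tr}\big(Qu(w)Qu(w)^*\big)\le(\varepsilon n)^m.$$

Set $c=(2\varepsilon n)^{-1/2}$ and $u_i=u(x_i)$. The function $T(w)=c^{|w|}u(w)$ is positive definite by (F5), and $\sum_w|\tau(T(w))|^2\le\sum_m2^{-m}<\infty$. Lemma 3 gives a ucp map
$$\Psi:L(\mathbb F_n)\to N_0,\qquad\Psi(\lambda(x_i))=c\,u_i.$$
From now on let $N_0$ act on $L^2(N_0)$, with trace vector $\xi$ and canonical conjugation $J$.

**Step 3: the case $B=C_r^*(\mathbb F_2)$.** Embed $\mathbb F_n$ in $\mathbb F_2$. Let $\Theta$ be the canonical expectation of $B$ onto $C_r^*(\mathbb F_n)$, followed by $\Psi$. By (W), (F3) and (2),
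$$cn=\sum_i\langle Ju_iJ\,\Theta(\lambda(x_i))\xi,\xi\rangle\le\Big\|\sum_iJu_iJ\otimes\lambda(x_i)\Big\|_{\min}\le2\sqrt n.$$
This says $(2\varepsilon)^{-1/2}\le2$, which is false for small $\varepsilon$.

**Step 4: the case $B=\mathcal B(\ell^2)$.** Apply Lemma 4 to the unitaries $Ju_iJ\in N_0'$. Write the resulting projection as $JqJ$ with $q\in N_0$, and put $\Theta=\Psi\circ\Lambda$. Since $\tau(q)\ge3/4$, we have $\tau(u_iqu_i^*q)\ge2\tau(q)-1\ge1/2$. By (W) and (F3),
$$\frac{cn}2\le\sum_i\langle Jqu_iqJ\,\Theta(V_i)\xi,\xi\rangle\le\Big\|\sum_iJqu_iqJ\otimes V_i\Big\|_{\min}\le C\sqrt n.$$
This says $(2\varepsilon)^{-1/2}\le2C$, which is again false for small $\varepsilon$. ∎

### Proof of Theorem A

Nuclearity implies conditions 2 and 3. Conversely, put $B=\mathcal B(\ell^2)$ under condition 2, and $B=C_r^*(\mathbb F_2)$ under condition 3. In both cases $A\otimes_{\max}B=A\otimes B$, using (F1) in the first. In both cases the canonical map $A^{**}\odot B\to(A\otimes B)^{**}$ is min-continuous by (F2).

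Let $\pi$ and $\sigma$ be commuting unital representations of $A^{**}$ and $B$, with $\pi$ normal. They define a representation of $A\otimes B$, which extends normally to $(A\otimes B)^{**}$. The composition of this extension with the canonical map is $\pi\times\sigma$, because both are normal in the first variable. Hence $\pi\times\sigma$ is min-continuous.

By Theorem B, $A^{**}$ is injective, so $A$ is nuclear. ∎

## 5. Proof of Theorem C

If $G$ is amenable, then $C_r^*(G)$ is nuclear and has the LLP. Assume now that $G$ is non-amenable and that $C_r^*(G)$ has the LLP.

Without local reflexivity we cannot use the projection $q$ of Lemma 4. Instead we combine an assignment of edges to vertices with random rank-one coefficients. I owe this combination to my recollection of the recent solution of Dixmier's problem [OA]; no result of that paper is used.

**Step 1: generators.** Apply Lemma 1 to $\lambda_G$, with $l$ large. Put $n=d^l$, $s_i=u(x_i)$ and $r=\lceil4\kappa^ln\rceil\le n$. Then
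$$\Big\|\sum_i\big(\lambda(s_i)+\lambda(s_i)^*\big)\Big\|\le r,\qquad\#\{w\in\ker u:|w|=m\}\le r^m.\tag{4}$$

Consider the multigraph on $G$ with an edge from $g$ to $s_ig$ for each pair $(g,i)$. Testing the first inequality on indicator functions shows that every finite subgraph has a vertex of degree at most $r$. Assign the incident edges to that vertex, delete it, and repeat.

By compactness, each edge of the whole graph can be assigned to its head or its tail so that no vertex receives more than $r$ edges. This gives projections $P_i^\pm\in\ell^\infty(G)$ with
$$\lambda(s_i)=P_i^+\lambda(s_i)+\lambda(s_i)P_i^-,\qquad\sum_i(P_i^++P_i^-)\le r.\tag{5}$$

**Step 2: vectors.** Let $k=\lceil32r\log(2n)\rceil$. We claim that there are unit vectors $y_1,\dots,y_{2n}\in\mathbb R^k$ with
$$|\langle y_i,y_j\rangle|^2\le\frac1{4r}\quad(i\ne j),\qquad\Big\|\sum_{i\in I}y_iy_i^*\Big\|\le64\quad(|I|\le r).\tag{6}$$

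Choose all coordinates independently and uniformly from $\{\pm k^{-1/2}\}$. By Hoeffding's inequality, the first condition fails with probability at most $4n^2e^{-k/(8r)}\le(2n)^{-2}$.

For $|I|=r$, let $Y_I$ be the matrix with columns $y_i$, $i\in I$. For fixed real unit vectors $\xi$ and $\eta$, Hoeffding's inequality gives $\mathbf P(\langle Y_I\eta,\xi\rangle>4)\le e^{-8k}$. The norm $\|Y_I\|$ is at most twice the maximum of this form over $\frac14$-nets of the two spheres. These nets can be chosen of sizes at most $9^r$ and $9^k$. So the second condition fails with probability at most $(2n)^r9^{k+r}e^{-8k}\le e^{-3k}$. This proves the claim.

**Step 3: a lower bound.** Let $N=M_k\otimes L(G)$, acting on $L^2(N,\tau)$, and put
$$a_i=y_iy_{n+i}^*\otimes\lambda(s_i)\in M_k\otimes C_r^*(G).$$
Let $T$ be the positive definite function associated with the $a_i$ in (F5).

Each pair of consecutive letters in a reduced word contributes an inner product of two vectors $y_j$ with distinct indices. Hence $\|T(w)\|^2\le(4r)^{1-|w|}$. Also, $\tau(T(w))=0$ unless $w\in\ker u$. By (4), $\tau\circ T\in\ell^2(\mathbb F_n)$.

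Lemma 3, applied to $JT(\cdot)J$, gives a ucp map $L(\mathbb F_n)\to N'$ sending $\lambda(x_i)$ to $Ja_iJ$. Compose it with a map $\Lambda$ from Lemma 4, applied to the algebra $\mathbb C$. We obtain contractions $V_i$ and a ucp map $\Theta:\mathcal B(\ell^2)\to N'$ with $\Theta(V_i)=Ja_iJ$.

The product map on $(M_k\otimes C_r^*(G))\odot\mathcal B(\ell^2)$ is max-contractive by (F3), hence min-contractive by (F1). Evaluating at the trace vector gives
$$\frac nk=\sum_i\tau(a_ia_i^*)\le\Big\|\sum_ia_i\otimes V_i\Big\|_{\min}.$$

**Step 4: an upper bound.** Split $\sum a_i\otimes V_i$ into two sums using (5). By (1), (5) and (6), the first sum has norm at most
$$\Big\|\sum_iy_iy_i^*\otimes P_i^+\Big\|^{1/2}\Big\|\sum_iy_{n+i}y_{n+i}^*\Big\|^{1/2}\le8\cdot8\lceil n/r\rceil^{1/2}.$$
The second sum has the same bound. Therefore
$$\frac{n}{33\,r\log(2n)}\le\frac nk\le128\lceil n/r\rceil^{1/2}.$$
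But $n/r\ge\kappa^{-l}/5$ grows exponentially in $l$, while $\log(2n)$ grows linearly. This is a contradiction for large $l$. ∎

## 6. Proof of Theorem D

We recall the construction of [KSSS]. Let $D$ be a $G$-C\*-algebra, and let $p'$ be the exponent conjugate to $p$. A representation $\pi:D\to\mathcal B(K)$ induces regular representations of the algebraic crossed product on $\ell^p(G;K)$ and $\ell^{p'}(G;K)$. The supremum of all the resulting norms is a \*-algebra norm $\|\cdot\|_{\mathrm{PF}_p^*}$. The crossed product $D\rtimes_{\mathrm{PF}_p}G$ is the enveloping C\*-algebra of the completion.

An element $f=\sum_g\lambda_gf_g$ sends $\delta_1\otimes\xi$ to $(\pi(f_g)\xi)_g$. So Hölder's inequality gives
$$\Big|\sum_g\langle\pi(f_g)\xi,\eta_g\rangle\Big|\le\|f\|_{\mathrm{PF}_p^*}\,\|\xi\|\,\Big(\sum_g\|\eta_g\|^p\Big)^{1/p}.\tag{7}$$

An action on a von Neumann algebra $M$ is *amenable* if there is an equivariant conditional expectation $\ell^\infty(G,M)\to M$. An action on a C\*-algebra $A$ is amenable if the action on $A^{**}$ is [AD].

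Fix a non-amenable action $\alpha$ on $A$, and fix $p\in(2,\infty)$.

**Step 1: the core.** Put $M=A^{**}$. Its continuous core $\widetilde M$ is generated by $M$ and a one-parameter unitary group $(h^{it})$. The action extends canonically to $\widetilde M$. The extension preserves the trace $\tau$, commutes with the dual action, and satisfies $\alpha_g(h^{it})\in Mh^{it}$ [HS, Section 12].

Averaging the dual action with an invariant mean gives an equivariant expectation $\widetilde M\to M$. Hence the action on $\widetilde M$ is also non-amenable.

Consider the von Neumann crossed product
$$N=\widetilde M\rtimes G\ \subset\ \mathcal N=\widetilde M\mathbin{\bar\otimes}\mathcal B(\ell^2(G)).$$
Let $E:N\to\widetilde M$ be the canonical expectation. Equip $N$ with the trace $\tau\circ E$, again written $\tau$, and $\mathcal N$ with the tensor product trace $\mathrm{Tr}$.

There is no conditional expectation $\mathcal N\to N$. Indeed, composing one with $E$ and restricting to the diagonal would show that the action on $\widetilde M$ is amenable.

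Apply Lemma 2, using the $\tau$-finite projections of $\widetilde M$. We obtain a projection $e\in N$ and a $\tau$-finite projection $e_0\in\widetilde M$ with $e\le e_0$. Normalize $\tau(e)=1$. Choose $\varepsilon$ with $10\varepsilon^{1-2/p}<1$. Take $u:\mathbb F_n\to\mathcal U(eNe)$ satisfying (3), with $n>5$, and put $c=(5/n)^{1/2}$.

**Step 2: decay.** Define
$$F_m(g)=\sum_{|w|=m}\|E(\lambda_g^*u(w))\|_2^2.$$
Parseval's identity gives $\|F_m\|_1\le(2n)^m$.

Let $Q_g=1\otimes e_{gg}\in\mathcal N$. The $(g,g')$ entry of $x\in N$ is $E(\lambda_g^*x\lambda_{g'})$. Hence $\|eQ_ge\|_2^2\le\mathrm{Tr}(eQ_ge)=1$, and (3) gives
$$F_m(g)=\sum_{|w|=m}\mathrm{Tr}\big(eQ_ge\;u(w)\,eQ_1e\,u(w)^*\big)\le(\varepsilon n)^m.$$
Combining the two bounds gives $\|F_m\|_{p/2}\le(2\varepsilon^{1-2/p}n)^m$. By the choice of $\varepsilon$ and $c$,
$$\sum_mc^{2m}F_m\in\ell^{p/2}(G).\tag{8}$$

**Step 3: a $\mathrm{PF}_p^*$-continuous representation.** On $L^2(N)e\otimes H_c$, let $N$ act by left multiplication, and let $\mathbb F_n$ act by
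$$v(w)(\zeta\otimes\eta)=\zeta u(w)^*\otimes\pi_c(w)\eta.$$
These actions commute. They give a \*-representation $\Pi$ of $\mathcal A=(A\odot\mathbb C\mathbb F_n)\rtimes_{\rm alg}G$. Equip $\mathcal A$ with the $\mathrm{PF}_p^*$-norm for the coefficient algebra $D_n=A\otimes C_r^*(\mathbb F_n)$.

The vectors $\zeta_b=be\otimes\Omega$, for $b\in\widetilde M$, form a cyclic set for $\Pi$. Since $e\le e_0$, we have
$$\langle\Pi(\lambda_g(a\otimes w))\zeta_b,\zeta_b\rangle=c^{|w|}\big\langle abe_0,\ \alpha_{g^{-1}}(b)E(\lambda_g^*u(w))\big\rangle_{L^2(\widetilde M)}.$$
Thus this vector functional has the form in (7), where $\pi$ is the natural representation of $D_n$ on $L^2(\widetilde M)\otimes\ell^2(\mathbb F_n)$ and
$$\xi=be_0\otimes\delta_1,\qquad\eta_g=\sum_wc^{|w|}\alpha_{g^{-1}}(b)E(\lambda_g^*u(w))\otimes\delta_w.$$
By (8), $\sum_g\|\eta_g\|^p<\infty$. So the functional is continuous.

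Now argue as in [CHH]. Let $f=f^*$ and $y$ belong to $\mathcal A$. The spectral measure of $\Pi(f)$ at the vector $\Pi(y)\zeta_b$ has $j$-th moment $O(\|f\|_{\mathrm{PF}_p^*}^j)$. These vectors are total, so $\|\Pi(f)\|\le\|f\|_{\mathrm{PF}_p^*}$. It follows that $\Pi$ extends to $D_n\rtimes_{\mathrm{PF}_p}G$.

**Step 4: $\Pi$ is not reduced.** Suppose that $\Pi$ factors through $D_n\rtimes_rG=(A\rtimes_rG)\otimes C_r^*(\mathbb F_n)$. By Arveson's extension theorem and a multiplicative domain argument [BO, Proposition 3.6.5], $v$ extends to a ucp map from $\mathcal B(\ell^2(\mathbb F_n))$ into the commutant of $M\rtimes G$.

The unitaries $h^{it}$ normalize $M\rtimes G$, commute with $v$, and together with $M\rtimes G$ generate $N$. Averaging over $\operatorname{Ad}h^{it}$ with an invariant mean therefore gives a ucp extension of $v$ whose range commutes with $N$. By (F3) and (2),
$$\sqrt{5n}=cn=\sum_i\langle u(x_i)v(x_i)\zeta_1,\zeta_1\rangle\le2\sqrt n,$$
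which is absurd. Hence $D_n\rtimes_{\mathrm{PF}_p}G\ne D_n\rtimes_rG$.

**Step 5: conclusion.** An embedding $\mathbb F_n\le\mathbb F_2$ makes $D_n$ the range of an equivariant conditional expectation on $D=A\otimes C_r^*(\mathbb F_2)$. Both $\rtimes_r$ and $\rtimes_{\mathrm{PF}_p}$ are functorial for equivariant completely positive maps [KSSS, Theorem A]. So both functors preserve this inclusion, and $D\rtimes_{\mathrm{PF}_p}G\neq D\rtimes_rG$.

By Riesz–Thorin interpolation, the norm of each $f$ in $D\rtimes_{\mathrm{PF}_p}G$ tends to its reduced norm as $p\downarrow2$ [KSSS, proof of Theorem 5.3]. So any fixed non-reduced completion differs from $D\rtimes_{\mathrm{PF}_p}G$ for all $p$ close to $2$. Applying this to the maximal completion, and to each $\mathrm{PF}_{p_0}$-completion, gives the remaining assertions. ∎

## 7. Proof of Theorem E

The algebra $\mathrm{PF}_p^*(G)$ is the completion of $\mathbb CG$ in the larger of the convolution norms on $\ell^p(G)$ and $\ell^{p'}(G)$. The algebra $C^*_{\ell^p}(G)$ is the completion with respect to all unitary representations having a dense subspace of vectors with $\ell^p$ coefficients. It is canonically a quotient of $C^*(\mathrm{PF}_p^*(G))$ [SW].

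We exhibit a state that does not descend to this quotient. The obstruction adapts the spectral measure proof of relative property (T) [Bu]. Compare [Sh] for the $L^p$-completions of $\mathbb R^2\rtimes\mathrm{SL}_2(\mathbb R)$.

Choose $n>5$ so large that $c=(5/n)^{1/2}$ satisfies $2nc^p<1$. Take high powers $\hat x_1,\dots,\hat x_n$ of hyperbolic matrices in $\mathrm{SL}_2(\mathbb Z)$ with $2n$ distinct eigenlines. There are then disjoint open cones $X_i^\pm\subset\mathbb R^2\setminus\{0\}$ such that $\hat x_i$ maps every nonzero vector outside $X_i^-$ into $X_i^+$. By ping-pong, the inverse transposes $x_i$ of the $\hat x_i$ freely generate a subgroup $\mathbb F_n$.

Define $\phi(wy)=c^{|w|}$ for $w\in\mathbb F_n$ and $y\in\mathbb Z^2$, and let $\phi=0$ outside $\mathbb Z^2\rtimes\mathbb F_n$. This is a positive definite function on $G$.

**$\phi$ is a state of $C^*(\mathrm{PF}_p^*(G))$.** Let $K_j$ be Følner sets in $\mathbb Z^2$. Define functions supported on $\mathbb Z^2\rtimes\mathbb F_n$ by
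$$\xi_j=|K_j|^{-1/p'}1_{K_j},\qquad\eta_j(wy)=|K_j|^{-1/p}c^{|w|}1_{K_j}(y).$$
Then $\|\xi_j\|_{p'}=1$ and $\|\eta_j\|_p^p\le\sum_m(2nc^p)^m<\infty$. Moreover, $\langle\lambda(g)\xi_j,\eta_j\rangle\to\phi(g)$ for every $g\in G$. So $\phi$ is a continuous positive functional on $\mathrm{PF}_p^*(G)$, and it extends to the enveloping C\*-algebra.

**$\phi$ is not a state of $C^*_{\ell^p}(G)$.** Suppose it were. Then $\phi$ would be a pointwise limit of functions $\langle\pi(\cdot)\zeta_j,\zeta_j\rangle$, where the $\zeta_j$ are unit vectors and $\pi$ is a direct sum of $\ell^p$-representations.

Let $P$ be the spectral measure of $\pi|_{\mathbb Z^2}$ on $\mathbb T^2=(-\frac12,\frac12]^2$. The coefficients of $\pi$ vanish at infinity, so $P(\{0\})=0$. Since $\phi=1$ on $\mathbb Z^2$, we have $\|P(V)\zeta_j-\zeta_j\|\to0$ for every neighbourhood $V$ of $0$.

Take $V$ so small that every $\hat x_iV$ lies in the open square. Let $P_i^\pm$ be the spectral projection of the part of $X_i^\pm$ inside the square. Covariance and $P(\{0\})=0$ show that $\pi(x_i)$ maps the range of $P(V\setminus X_i^-)$ into the range of $P_i^+$. Hence
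$$|\langle\pi(x_i)\zeta_j,\zeta_j\rangle|\le\|P_i^-\zeta_j\|+\|P_i^+\zeta_j\|+o(1).$$
The $2n$ projections $P_i^\pm$ are mutually orthogonal. Summing over $i$ and applying Cauchy–Schwarz gives $\sqrt{5n}=nc\le\sqrt{2n}$, a contradiction. ∎
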